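\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}

\newcommand{\C}{{\mathbb{C}}}
\newcommand{\F}{{\mathbb{F}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\oQ}{\overline{\Q}}
\newcommand{\oZ}{\overline{\Z}}
\newcommand{\oK}{\overline{K}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Lie}{\mathrm{Lie}\,}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Spf}{\mathrm{Spf}\,}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Eh}{{\mathcal E}}
\newcommand{\Fh}{{\mathcal F}}
\newcommand{\Oh}{{\mathcal O}}
\newcommand{\hOh}{\widehat{\Oh}}
\newcommand{\Th}{{\mathcal T}}
\newcommand{\Uh}{{\mathcal U}}
\newcommand{\Vh}{{\mathcal V}}
\newcommand{\eg}{{\mathfrak{g}}}
\newcommand{\emm}{{\mathfrak{m}}}
\newcommand{\eo}{\mathfrak{o}}
\newcommand{\eB}{\mathfrak{B}}
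\newcommand{\eX}{{\mathfrak X}}
\newcommand{\eY}{{\mathfrak Y}}
\newcommand{\tX}{\tilde{X}}
\newcommand{\tR}{\tilde{R}}
\newcommand{\tx}{\tilde{x}}
\newcommand{\ty}{\tilde{y}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{cor}[theorem]{Corollary}
\newenvironment{proof}{\noindent {\bf Proof}}{\mbox{}\hspace*{\fill}$\Box$\medskip}

\begin{document}
\title{Analytic Tannaka duality and ramification for vector bundles on $p$-adic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
\label{sec:1}

Let $X$ be a smooth projective curve over $\oQ_p$. In \cite{DW2} Deninger and Werner constructed parallel transport along \'etale paths for the category $\eB^{ps}$ of degree zero bundles with potentially strongly semistable reduction. In \cite{DW3} they proved that this category is Tannakian, with $\pi_1(X,x)$ as the group of components of its dual. The identity component is huge, and the abstract tensor category does not tell which points of the dual group are parallel transports. One would like to characterize these points, and also the representations of $\pi_1(X,x)$ which arise. We solve the first problem, and we solve the second for representations over $\Q_p$.

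Our first main result, theorem \ref{t:duality}, says that a tensor isomorphism between the fibre functors at two points is a parallel transport if and only if it depends rigid analytically on the bundle. So the \'etale fundamental groupoid is the Tannaka dual of $\eB^{ps}$ in an analytic sense, and the $p$-adic Narasimhan--Seshadri correspondence is the only analytic extension of the monodromy of finite bundles. The abelian prototype is Tate's description of the Tate module of a $p$-divisible group by characters of its dual \cite{Ta}, cf. \cite{DW1}. The idea of refining Tannaka duality by a condition in families goes back to Chu \cite{Chu}, who used continuity for unitary representations. Our proof rests on a theorem of Amitsur on generic matrices.

The second main result, theorem \ref{t:ram}, holds for smooth varieties of any dimension. A $\Q_p$-representation of the geometric fundamental group comes from a vector bundle, i.e. has vanishing Higgs field in the theory of Faltings \cite{Fa}, if and only if it is finitely ramified at a single vertical valuation. It is then finitely ramified at all of them. For curves, these are the representations which come from the special fibre after an explicit finite covering (corollary \ref{c:curves}). The local input, theorem \ref{t:sen}, extends Sen's theorem on $\C_p$-admissible representations to every complete valued field of mixed characteristic.

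Sen \cite{Se} treated discrete valuations with perfect residue field. Ohkubo \cite{Oh} allowed imperfect residue fields, and He \cite{He1} compared inertia groups with Sen operators on varieties over discretely valued fields. These results concern arithmetic fundamental groups, whereas our representations need not extend to one. In \cite{He2} He studies the opposite extreme, where non-degeneracy of the Sen operator forces perfectoid stalks. For other work on the vanishing of the Higgs field see \cite{DK}.

Section \ref{sec:2} contains the consequence of Amitsur's theorem that we need, and section \ref{sec:3} treats parallel transport in families. We do not address the question whether all semistable bundles of degree zero lie in $\eB^{ps}$; see \cite{XZ} for a recent discussion. Nothing below depends on its answer.

\section{Equivariant matrix functions}
\label{sec:2}

We write $\eo$ for the ring of integers of $\C_p$, $\emm$ for its maximal ideal and $k=\overline{\F}_p$ for the residue field. The norm of a matrix, or of a tuple of matrices, is the maximum of the norms of the entries. The group $\GL_r$ acts on $M_r^m$ by simultaneous conjugation.

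The following is a form of Amitsur's theorem \cite{Am} that generic matrices generate a division algebra. We recall the argument.

\begin{lemma}
\label{l:amitsur}
Let $\Phi:M_r^m\to M_r$ be a non-zero $\GL_r(k)$-equivariant polynomial map over $k$. Then the polynomial $\det\Phi$ is non-zero.
\end{lemma}

\begin{proof}
Choose a field $L\supset k$ and a central division algebra $D$ of degree $r$ over $L$. An example is the skew Laurent series field $k(s_1,\dots,s_r)((t;\sigma))$ over its centre, where $\sigma$ permutes the $s_i$ cyclically. Identify $D\otimes_L L^{\mathrm{sep}}$ with $M_r(L^{\mathrm{sep}})$. Then $D$ is the fixed set of a Galois action of the form $a\mapsto c_\tau\,\tau(a)\,c_\tau^{-1}$.

The equivariance of $\Phi$ is a polynomial identity, so it persists over $L^{\mathrm{sep}}$. As the coefficients of $\Phi$ lie in $k$, we get $\Phi(D^m)\subset D$. Since $L$ is infinite, $D^m$ is Zariski dense in $M_r(L^{\mathrm{sep}})^m$. Hence $\Phi$ takes a non-zero value in $D$, and this value is invertible.
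\end{proof}

Let $\C_p\langle A\rangle$ be the Tate algebra in the $mr^2$ entries of $A=(A_1,\dots,A_m)$. It is the ring of functions on the polydisc $M_r(\eo)^m$.

\begin{prop}
\label{p:schwarz}
Let $G\in\GL_r(\C_p\langle A\rangle)$ satisfy $G(0)=1$ and $G(hAh^{-1})=hG(A)h^{-1}$ for all $h\in\GL_r(\eo)$ and $A\in M_r(\eo)^m$. Then
\[
|G(A)-1|\le|A|\quad\mbox{for all }A\in M_r(\eo)^m .
\]
\end{prop}

\begin{proof}
The function $\det G$ is a unit of the Tate algebra, so its Gauss norm is $|\det G(0)|=1$. Let $|c|$ with $c\in\C_p$ be the Gauss norm of $G$, and suppose that $|c|>1$. The reduction of $c^{-1}G$ modulo $\emm$ is a non-zero equivariant polynomial map. Its determinant is the reduction of $c^{-r}\det G$, which is zero. This contradicts lemma \ref{l:amitsur}. Thus $G-1$ is a power series with coefficients in $M_r(\eo)$ and without constant term, and the estimate follows.
\end{proof}

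No bound on $G$ was assumed, and the estimate does not depend on $m$. We will use it in a tower of coverings, in which $m$ grows with the genus.

\section{Families of vector bundles on $p$-adic curves}
\label{sec:3}

Let $X$ be a connected smooth projective curve over $\oQ_p$. We assume that its genus is at least one, since all our statements are trivial for the projective line. Vector bundles on $X_{\C_p}$ are identified with those on the rigid space $X^{\an}$ over $\C_p$. Models are taken over $\oZ_p$. For a model $\eX$ we denote by $\widehat{\eX}$ the $p$-adic completion of $\eX\otimes\eo$.

A bundle $E$ belongs to $\eB^{ps}$ if its pullback along some finite morphism of smooth projective curves extends to a model in such a way that the special fibre is strongly semistable of degree zero. For $E$ in $\eB^{ps}$ and an \'etale path $\gamma$ from $x$ to $y$ in $X(\C_p)$, let $\rho_E(\gamma):E_x\to E_y$ be the parallel transport of \cite{DW2}. It is functorial in $E$ and $\gamma$, and compatible with tensor products and with pullback along morphisms of curves. We write $\rho_{E,x}$ for the resulting representation of $\pi_1(X,x)$.

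Let $\tX$ be the inverse limit of the analytifications of the pointed connected finite \'etale coverings of $X$. We use two known facts.\\[1mm]
i) $\tX$ is a perfectoid space. Its topological space is the inverse limit of those of the coverings, and every function on an open subset is locally a uniform limit of functions defined at finite levels \cite{BG}.\\
ii) We have $H^0(\tX,\Oh)=\C_p$, and $H^1(\tX,\Oh^+)$ is killed by $\emm$. This follows from the primitive comparison theorem of \cite{Sch}, see \cite{Heu1}, \S\,4.\\[1mm]
A pair of points $\tx,\ty\in\tX(\C_p)$ determines an \'etale path between their images, and every path arises in this way. The next result is due to Xu and W\"urthen.

\begin{theorem}
\label{t:known}
The pullback to $\tX$ of a bundle $E$ in $\eB^{ps}$ is trivial. If $\gamma$ is the path determined by $\tx$ and $\ty$, then $\rho_E(\gamma)\,s(\tx)=s(\ty)$ for all $s\in H^0(\tX,E)$.
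\end{theorem}

\begin{proof}
See \cite{Xu} and \cite{Wu}. The assertion amounts to a natural isomorphism between $E\otimes\hOh$ and the tensor product of $\hOh$ with the local system $\rho_E$. Here $\hOh$ is the completed structure sheaf. It is enough to know this for bundles with strongly semistable reduction, because an equivariant isomorphism of $\hOh$-bundles descends along a possibly ramified finite Galois covering, which is a $v$-covering.
\end{proof}

Let $\eX$ be a semistable model of a curve. Its special fibre is a union of two affine open sets, and so is $\widehat{\eX}$. We call such a pair a chart. We write $U_1,U_2$ for the generic fibres of the two formal open sets, $U_{12}$ for their intersection, and $R_1,R_2,R_{12}$ for the rings of formal functions. Since the special fibre is reduced, these are the rings of analytic functions of norm at most one. The $\eo$-module $H^1(\widehat{\eX},\Oh)$ is finitely generated. So there are $f_1,\dots,f_m\in R_{12}$ with
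\begin{equation}
\label{eq:1}
R_{12}=R_1+R_2+\eo f_1+\dots+\eo f_m .
\end{equation}
Bases of bundles are written as row vectors. For two bases $e$ and $s$, the notation $e\equiv s\bmod p^n$ means that $e=sb$ with $b\in1+p^nM_r(\Oh^+)$.

\begin{prop}
\label{p:normal}
Let $E$ be a bundle of rank $r$ on $X_{\C_p}$ which has a basis $s$ over $\tX$, and let $n\ge1$. Then there are a finite \'etale Galois covering $X'\to X$, a semistable model of $X'$ with a chart and functions $f_j$ as in (\ref{eq:1}), and bases $e_i$ of $E$ over $U_i$, such that $e_i\equiv s\bmod p$ and
\[
e_2=e_1\Bigl(1+p\sum_{j=1}^mA_jf_j\Bigr)\quad\mbox{with }A_j\in p^nM_r(\eo).
\]
In particular $E$ lies in $\eB^{ps}$.
\end{prop}

\begin{proof}
By i) we can approximate $s$ locally by bases defined at finite levels. As $\tX$ is quasi-compact, we find a Galois covering $X'$, a finite covering of $X'^{\,\an}$ by quasi-compact open sets $V_a$, and bases $s_a$ of $E$ over $V_a$ with $s_a\equiv s\bmod p^{n+1}$. By Raynaud's theory of formal models and semistable reduction, there is a semistable model $\eX'$ of $X'$ for which all $V_a$ come from open subsets of $\widehat{\eX}'$. The $s_a$ then define a vector bundle on $\widehat{\eX}'$ together with a trivialization modulo $p^{n+1}$. This bundle is algebraizable, so $E$ lies in $\eB^{ps}$.

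Choose a chart and lift the trivialization to bases $e_1,e_2$ on its two open sets. Then $e_i\equiv s\bmod p^{n+1}$, and $e_2=e_1u$ with $u\equiv1\bmod p^{n+1}$. Suppose that for some $l\ge n+1$ we have
\[
u\equiv1+p\sum_jA_jf_j\bmod p^l\quad\mbox{with }A_j\in p^nM_r(\eo).
\]
By (\ref{eq:1}) the difference of the two sides is $p^l(c_1-c_2+\sum_jA_j'f_j)$ with $c_i\in M_r(R_i)$ and $A'_j\in M_r(\eo)$. Replace $e_i$ by $e_i(1+p^lc_i)$ and $A_j$ by $A_j+p^{l-1}A'_j$. Then the congruence holds modulo $p^{l+1}$. The process converges and gives the assertion.
\end{proof}

Now let $S$ be the closed unit polydisc over $\C_p$ with coordinates $t=(t_1,\dots,t_N)$. A family over $S$ is a vector bundle $\Eh$ on $X^{\an}\times S$. We write $\Eh_t$ for its fibre over $t\in\eo^N$, and $\Eh_x$ for its restriction to $\{x\}\times S$.

\begin{defn}
\label{d:family}
A family $\Eh$ has potentially trivial reduction if there are a finite morphism $\alpha:Y\to X$ of connected smooth projective curves over $\oQ_p$ and a semistable model $\eY$ of $Y$ with the following property: $\alpha^*\Eh$ extends to a vector bundle on $\widehat{\eY}\times\Spf\eo\langle t\rangle$ which is trivial modulo some $\varpi\in\emm\setminus\{0\}$.
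\end{defn}

All fibres of such a family lie in $\eB^{ps}$. By theorem \ref{t:known} and proposition \ref{p:normal}, for $N=0$ we get exactly the objects of $\eB^{ps}$.

\begin{prop}
\label{p:analytic}
Let $\Eh$ have potentially trivial reduction and let $\gamma$ be an \'etale path from $x$ to $y$. Then the maps $\rho_{\Eh_t}(\gamma)$ are the fibres of a morphism $\Eh_x\to\Eh_y$ of vector bundles on $S$.
\end{prop}

\begin{proof}
Take $\alpha:Y\to X$ as in definition \ref{d:family}, and let $X_1$ be the maximal \'etale subcovering. The path $\gamma$ lifts to $X_1$. Since $\pi_1(Y)\to\pi_1(X_1)$ is surjective, it also lifts to $Y$. So we may assume that $Y=X$. In a chart of $\eY$ the family has bases $e_1$ and $e_2=e_1u$, where $u=1+\varpi a$ and $a\in M_r(R_{12}\langle t\rangle)$.

Let $\tR_1,\tR_2,\tR_{12}$ be the rings of sections of $\Oh^+$ over the preimages of $U_1,U_2,U_{12}$ in $\tX$. The quotient $\tR_{12}/(\tR_1+\tR_2)$ injects into $H^1(\tX,\Oh^+)$, so it is killed by $\emm$. We apply this to each coefficient of $a$, after taking out a power of $p$ which tends to zero with the coefficient. This gives
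\[
\varpi^{1/4}a=a_1-a_2\quad\mbox{with }a_i\in M_r(\tR_i\langle t\rangle).
\]
Replacing $e_i$ by $e_i(1+\varpi^{3/4}a_i)$, we obtain a transition matrix congruent to $1$ modulo $\varpi^{3/2}$. By iteration we find $b_i\in\GL_r(\tR_i\langle t\rangle)$ with $e_1b_1=e_2b_2$. For each $t$ this is a basis of $\Eh_t$ over $\tX$.

Let $\gamma$ be determined by $\tx$ and $\ty$, and let $x\in U_i$ and $y\in U_j$. By theorem \ref{t:known}, the matrix of $\rho_{\Eh_t}(\gamma)$ in the bases $e_i(x)$ and $e_j(y)$ is the value at $t$ of $b_j(\ty)\,b_i(\tx)^{-1}\in\GL_r(\eo\langle t\rangle)$.
\end{proof}

\section{Analytic tensor isomorphisms}
\label{sec:4}

For $x\in X(\C_p)$ let $\omega_x$ be the fibre functor $E\mapsto E_x$ on $\eB^{ps}$. A tensor isomorphism $g:\omega_x\to\omega_y$ is a system of isomorphisms $g_E:E_x\to E_y$ which is natural in $E$ and compatible with tensor products.

\begin{defn}
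\label{d:analytic}
A tensor isomorphism $g:\omega_x\to\omega_y$ is analytic if, for every family $\Eh$ with potentially trivial reduction over a polydisc $S$, the maps $g_{\Eh_t}$ are the fibres of a morphism $\Eh_x\to\Eh_y$ of vector bundles on $S$.
\end{defn}

Such a morphism is invertible in every fibre and hence an isomorphism. Therefore composites and inverses of analytic tensor isomorphisms are analytic.

\begin{theorem}
\label{t:duality}
For all $x,y\in X(\C_p)$, parallel transport is a bijection from the set of \'etale paths from $x$ to $y$ onto the set of analytic tensor isomorphisms $\omega_x\to\omega_y$. In particular, $\pi_1(X,x)$ is the group of analytic tensor automorphisms of $\omega_x$.
\end{theorem}

\begin{proof}
Parallel transport is analytic by proposition \ref{p:analytic}. For a finite \'etale covering $\alpha:X'\to X$, the algebra $(\alpha_*\Oh)_x$ consists of the functions on $\alpha^{-1}(x)$. A tensor isomorphism $g$ respects the multiplication of $\alpha_*\Oh$. So it induces bijections $\alpha^{-1}(x)\to\alpha^{-1}(y)$ which are natural in $X'$, that is, an \'etale path. By theorem \ref{t:known}, the path induced by the parallel transport along $\gamma$ is $\gamma$ itself. This proves injectivity and reduces the theorem to the following assertion.

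\medskip
\noindent{\bf Claim} Let $g$ be an analytic tensor automorphism of $\omega_x$ which acts trivially on $(\alpha_*\Oh)_x$ for every finite \'etale covering $\alpha$. Then $g=1$.

\medskip
Let $E$ be a bundle of rank $r$ in $\eB^{ps}$. Fix a basis $s$ of $E$ over $\tX$ and a point $\tx$ above $x$. Given $n\ge1$, choose $\alpha:X'\to X$, the model $\eX'$, the chart and the functions $f_j$ as in proposition \ref{p:normal}. Let $x'$ be the image of $\tx$ in $X'$. It lies in $U_i$ for some $i$, which we fix.

Let $F$ be a bundle on $X'_{\C_p}$ such that $\alpha_*F$ lies in $\eB^{ps}$. The multiplication $\alpha_*\Oh\otimes\alpha_*F\to\alpha_*F$ is a morphism in $\eB^{ps}$. Hence $g_{\alpha_*F}$ is linear over $(\alpha_*\Oh)_x$, and it preserves the direct summand $F_{x'}$ of $(\alpha_*F)_x$. Let $g'_F$ be the induced automorphism of $F_{x'}$. It is natural in $F$, and it is the identity for trivial $F$. Naturality of $g$ for the morphism $E\to\alpha_*\alpha^*E$ gives
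\begin{equation}
\label{eq:2}
g'_{\alpha^*E}=g_E .
\end{equation}

Now let $S$ be the polydisc $M_r(\eo)^m$. Let $\Fh$ be the bundle on $X'^{\,\an}\times S$ obtained by gluing the trivial bundles on $U_1\times S$ and $U_2\times S$ with the matrix
\[
1+p\sum_{j=1}^mA_jf_j .
\]
It has a model on $\widehat{\eX}'\times\Spf\eo\langle A\rangle$ which is trivial modulo $p$. We have $\alpha^*\alpha_*\Fh=\bigoplus_\sigma\sigma^*\Fh$, where $\sigma$ runs over $\Gal(X'/X)$. Passing to a semistable model which dominates all Galois translates of $\eX'$, we see that $\alpha_*\Fh$ has potentially trivial reduction.

Let $G(A)$ be the matrix of $g'_{\Fh_A}$ in the standard basis over $U_i$. Since $g$ is analytic, $G$ lies in $\GL_r(\C_p\langle A\rangle)$. We have $G(0)=1$ because $\Fh_0$ is trivial. A matrix $h\in\GL_r(\eo)$, applied over both $U_1$ and $U_2$, defines an isomorphism $\Fh_A\to\Fh_{hAh^{-1}}$. By naturality, $G(hAh^{-1})=hG(A)h^{-1}$. So proposition \ref{p:schwarz} applies, and $|G(A)-1|\le|A|$ on $S$.

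By our choices, $\alpha^*E$ is isomorphic to $\Fh_A$ for some $A\equiv0\bmod p^n$, with $e_i$ corresponding to the standard basis. Because $e_i\equiv s\bmod p$, the bases $e_i(x')$ and $s(\tx)$ span the same lattice in $E_x$. By (\ref{eq:2}), the automorphism $g_E$ preserves this lattice and is congruent to $1$ modulo $p^n$ on it. The lattice does not depend on $n$. Hence $g_E=1$.
\end{proof}

Let $G^{ps}$ be the Tannaka dual of $(\eB^{ps},\omega_x)$, and let $\Th_{\fin}$ be the subcategory of bundles which are trivialized by finite \'etale coverings. Restriction to $\Th_{\fin}$ gives a surjection $G^{ps}(\C_p)\to\pi_1(X,x)$. Its kernel is very large. By \cite{DW3} the identity component of $G^{ps}$ already has a pro-torus quotient with character group $\Pic^0_X(\C_p)/\mathrm{tors}$.

\begin{cor}
\label{c:unique}
{\bf a}\quad Every fibre of $G^{ps}(\C_p)\to\pi_1(X,x)$ contains exactly one analytic element.\\
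{\bf b}\quad Suppose that to every \'etale path $\gamma$ there is attached an analytic tensor isomorphism $\rho'(\gamma)$ which is the usual monodromy on $\Th_{\fin}$. Then $\rho'$ is the parallel transport of Deninger and Werner.
\end{cor}

\begin{proof}
The proof of theorem \ref{t:duality} shows that restriction to $\Th_{\fin}$ is inverse to the bijection stated there.
\end{proof}

In {\bf b} we have not assumed continuity in $\gamma$, nor compatibility with composition of paths, with morphisms of curves or with $\Gal(\oQ_p/\Q_p)$. All of these follow from analyticity.

\section{Traces in $p$-adic Lie extensions}
\label{sec:5}

In this section $K$ is any field of characteristic zero which is complete for a real valuation $v$ with $v(p)=1$. Let $\bC$ be the completion of an algebraic closure $\oK$. For a finite extension $L/K$ we put
\[
\delta(L/K)=\inf_{y\in L^*}\bigl(v(\Tr_{L/K}\,y)-v(y)\bigr)=\inf\{-v(y):\Tr_{L/K}\,y=1\}\ \ge\ 0 .
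\]
For a tower $M/L/K$ we have
\begin{equation}
\label{eq:3}
\delta(M/K)=\delta(M/L)+\delta(L/K).
\end{equation}
Indeed, the first description gives the inequality $\ge$, and multiplying elements of trace one gives $\le$. The second description also shows that
\begin{equation}
\label{eq:4}
\delta(LK'/K')\le\delta(L/K)\quad\mbox{if $L$ and $K'$ are linearly disjoint over $K$.}
\end{equation}

We use the theorem of Ax \cite{Ax} in the following form. If $z\in\bC$ satisfies $v(\sigma z-z)\ge a$ for all $\sigma\in\Gal(\oK/L)$, then there is $z'\in L$ with $v(z-z')\ge a-2$.

The next lemma is a weak form, for arbitrary valuations, of an inequality of Hyodo \cite{Hy} for discrete ones.

\begin{lemma}
\label{l:double}
Assume that $K$ contains a primitive $p$-th root of unity $\zeta$. Let $M/K$ be cyclic of $p$-power degree, and let $L$ be the intermediate field with $[M:L]=p$. If $\delta(M/L)<\frac1{2(p-1)}$, then $\delta(M/K)\ge2\,\delta(L/K)$.
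\end{lemma}

\begin{proof}
Let $\sigma$ generate $\Gal(M/K)$ and put $\tau=\sigma^{[L:K]}$. Choose $\varepsilon$ with $\delta(M/L)<\varepsilon<\frac1{2(p-1)}$, and choose $y\in M$ with $\Tr_{M/L}\,y=1$ and $v(y)\ge-\varepsilon$. The element
\[
\xi=\sum_{i=0}^{p-1}\zeta^{-i}\tau^i(y)=1+\sum_{i=0}^{p-1}(\zeta^{-i}-1)\,\tau^i(y)
\]
satisfies $\tau\xi=\zeta\xi$ and $v(\xi-1)\ge a$, where $a=\frac1{p-1}-\varepsilon$. The quotient $\sigma\xi/\xi$ is fixed by $\tau$. So it equals $1+z$ with $z\in L$ and $v(z)\ge a$. Its norm from $L$ to $K$ is $\tau\xi/\xi=\zeta$.

On the other hand, this norm is $1+\Tr_{L/K}\,z$ up to terms of valuation at least $2a>\frac1{p-1}=v(\zeta-1)$. Hence $v(\Tr_{L/K}\,z)=\frac1{p-1}$, and therefore $\delta(L/K)\le\varepsilon$. Letting $\varepsilon$ decrease, we get $\delta(L/K)\le\delta(M/L)$. Now use (\ref{eq:3}).
\end{proof}

A continuous representation $\rho:\Gal(\oK/K)\to\GL_r(\Q_p)$ is called admissible if there is a matrix $B\in\GL_r(\bC)$ with $\sigma(B)=B\rho(\sigma)$ for all $\sigma$. Equivalently, the semilinear representation $\rho\otimes\bC$ is trivial. By Hilbert's theorem 90 this property can be checked over a finite extension of $K$. Let $K_\infty$ be the fixed field of the kernel of $\rho$.

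\begin{theorem}
\label{t:sen}
The representation $\rho$ is admissible if and only if there is a finite extension $K'/K$ such that $\delta(L/K')=0$ for all finite extensions $L/K'$ contained in $K'K_\infty$.
\end{theorem}

\begin{proof}
We may assume that the image $G$ of $\rho$ lies in $\GL_r(\Z_p)$. Let $G_n$ be the subgroup of elements congruent to $1$ modulo $p^n$, and let $K_n\subset K_\infty$ be its fixed field.

Assume first that the condition holds. Replacing $K$ by $K'$, we have $\delta(K_{n+1}/K_n)=0$ for all $n\ge1$. Choose $y_n\in K_{n+1}$ with trace $1$ to $K_n$ and $v(y_n)\ge-2^{-n-1}$. The formula $\mu(\sigma G_n)=\sigma(y_1\cdots y_{n-1})$ defines a $\bC$-valued measure on $G_1$ of total mass $1$, whose values have valuation at least $-\frac12$. The matrix $B=\int_{G_1}\rho(\sigma)^{-1}d\mu(\sigma)$ is congruent to $1$ modulo $p^{1/2}$, hence invertible. It satisfies $\tau(B)=B\rho(\tau)$ for $\tau\in G_1$. So $\rho$ is admissible.

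Conversely, let $\rho$ be admissible. We may assume that $K$ contains a primitive $p$-th root of unity. Following Sen \cite{Se}, we approximate $\rho$ on $G_n$ by an abelian representation.

The lattice $\eg=\Lie G\cap M_r(\Z_p)$ is a direct summand of $M_r(\Z_p)$. Choose linear forms $\ell_1,\dots,\ell_d$ on $M_r(\Z_p)$ which restrict to a basis of the dual of $\eg$. For large $n$ we have $G_n=\exp(p^n\eg)$. Then $\sigma\mapsto p^{-n}(\rho(\sigma)-1)$ is a surjective homomorphism $G_n\to\eg/p^{n-1}\eg$. Composing it with the $\ell_j$, we get characters
\[
\chi_j:G_n\longrightarrow\Z/p^{n-1}\Z .
\]
They define cyclic extensions $L_j/K_n$ of degree $p^{n-1}$ inside $K_\infty$. Their subextensions $L'_j$ of degree $p$ are linearly disjoint and have compositum $K_{n+1}$. Put $d_n=\delta(K_{n+1}/K_n)$. By (\ref{eq:3}) and (\ref{eq:4}),
\begin{equation}
\label{eq:5}
d_n\le\sum_{j=1}^d\delta(L_j'/K_n).
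\end{equation}

Next we bound $\delta(L_j/K_n)$ independently of $n$. Choose an integer $c\ge0$ such that $p^cB$ and $p^cB^{-1}$ have integral entries, and let $n>2c+4$. For $\sigma\in\Gal(\oK/K_n)$ we have $\sigma(B)\equiv B\bmod p^{n-c}$. By the theorem of Ax there is $B_n\in M_r(K_n)$ with $B_n\equiv B\bmod p^{n-c-2}$. This matrix is invertible, and $W=B_n^{-1}B$ satisfies
\[
W\equiv1\bmod p^{n-2c-2}\quad\mbox{and}\quad\sigma(W)=W\rho(\sigma)\ \mbox{ for }\sigma\in\Gal(\oK/K_n).
\]
Hence $z=p^{-n}\ell_j(W-1)$ satisfies $\sigma z-z\equiv\chi_j(\sigma)\bmod p^{n-2c-2}$. A second application of the theorem of Ax gives $z'\in L_j$ with $z'\equiv z\bmod p^{n-2c-4}$. Take $\sigma$ with $\chi_j(\sigma)=1$ and put $e=1-(\sigma z'-z')$. Then $v(e)\ge n-2c-4$, while $\Tr_{L_j/K_n}\,e=p^{n-1}$. Therefore
\begin{equation}
\label{eq:6}
\delta(L_j/K_n)\le c',\quad\mbox{where }c'=2c+3.
\end{equation}

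The extension $L_j/K_n$ consists of $n-1$ layers of degree $p$. By (\ref{eq:3}) and (\ref{eq:6}), at most $2(p-1)c'$ of them have $\delta\ge\frac1{2(p-1)}$. By lemma \ref{l:double}, each of the other layers above the first one at least doubles the value of $\delta$ over $K_n$. So
\[
\delta(L_j/K_n)\ge2^{\,n-2-2(p-1)c'}\,\delta(L'_j/K_n).
\]
Put $\Delta_n=\sum_{l\ge n}d_l$. Since $L_j\subset K_\infty$, we also have $\delta(L_j/K_n)\le\Delta_n$. Together with (\ref{eq:5}) and (\ref{eq:6}), this yields a constant $C$ such that
\[
d_n\le C\,2^{-n}\min(c',\Delta_n)\quad\mbox{for all large }n .
\]
The first bound shows that $\Delta_n$ is finite. Summing the second one, and using that $\Delta_l\le\Delta_n$ for $l\ge n$, we find $\Delta_n\le C\,2^{1-n}\Delta_n$. Hence $\Delta_n=0$ for large $n$, and we can take $K'=K_n$.
\end{proof}

Suppose that the infimum defining $\delta(L/K)$ is attained and that $L/K$ is Galois. If $\delta(L/K)=0$, some integer of $L$ has trace one. Modulo the maximal ideal, every trace is a multiple of the order of the inertia group, so this order is prime to $p$. The infimum is attained for discrete valuations, and we recover the theorem of Sen and Ohkubo that admissible representations have finite inertia. At the other extreme, $\delta$ vanishes identically over a perfectoid field, where all representations are admissible.

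\section{Representations over $\Q_p$}
\label{sec:6}

Let $Z$ be a connected smooth variety over $\oQ_p$. A vertical valuation of $Z$ is a valuation of its function field which extends the one on $\oQ_p$ and whose residue field has transcendence degree $\dim Z$ over $k$. By the reduced fibre theorem, its ring is the local ring at the generic point of the special fibre of a smooth affine $\oZ_p$-scheme. We can choose this scheme with integral special fibre and with generic fibre open in $Z$. A vertical valuation defines an inertia subgroup of $\pi_1(Z)$ up to conjugation.

A continuous representation $\rho:\pi_1(Z)\to\GL_r(\Q_p)$ gives an $\hOh$-module $\Vh=\rho\otimes\hOh$ on the pro-\'etale site of $Z^{\an}$. We say that $\rho$ comes from a vector bundle over an open set $W\subset Z^{\an}$ if $\Vh|_W\cong E\otimes\hOh$ for a vector bundle $E$ on $W$. Such a bundle $E$ is unique, and the property is local for the \'etale topology.

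We need the following statement from geometric Sen theory, see \cite{RC} and also \cite{Fa}, \cite{Heu2}. The space $Z^{\an}$ is covered by connected affinoids $U$ for which there are a finite \'etale surjection $U'\to U$, a vector bundle $M$ on $U'$ and endomorphisms $\theta_1,\dots,\theta_{\dim Z}$ of $M$ with the following property: $\rho$ comes from a vector bundle over an open set $W\subset U$ if and only if all $\theta_i$ vanish above $W$. The $\theta_i$ are the components of the Higgs field. By the identity theorem and the connectedness of $Z^{\an}$, it follows that
\begin{equation}
\label{eq:7}
\begin{array}{l}
\mbox{if $\rho$ comes from a vector bundle over one non-empty open set,}\\
\mbox{then it does so over $Z^{\an}$.}
\end{array}
\end{equation}

\begin{theorem}
\label{t:ram}
For a continuous representation $\rho:\pi_1(Z)\to\GL_r(\Q_p)$ the following are equivalent.\\
{\bf a}\quad $\rho$ comes from a vector bundle over $Z^{\an}$.\\
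{\bf b}\quad The inertia group of every vertical valuation has finite image under $\rho$.\\
{\bf c}\quad The inertia group of one vertical valuation has finite image under $\rho$.
\end{theorem}

\begin{proof}
Assume {\bf a}, and let $K$ be the completion of the function field at a vertical valuation. It is the completed residue field of a point of $Z^{\an}$. Evaluating the isomorphism $\Vh\cong E\otimes\hOh$ at a geometric point above it, we see that $\rho$ is admissible as a representation of $\Gal(\oK/K)$. Let $K'$ be as in theorem \ref{t:sen}. After enlarging $K'$ inside $K'K_\infty$, we may assume that $\rho(\Gal(\oK/K'))$ is a pro-$p$ group.

The field $K'$ is finite over the completion of a rational function field over $\C_p$ for the Gauss norm. Hence it is stable by the theorem of Grauert and Remmert, \cite{BGR}, 5.3.2, and its value group is divisible. So every finite extension $L/K'$ has an orthonormal basis, and the infimum defining $\delta(L/K')$ is attained at one of its members. By the remark after theorem \ref{t:sen}, the inertia groups of the finite Galois subextensions of $K'K_\infty/K'$ have order prime to $p$. Thus they are trivial, which proves {\bf b}.

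Clearly {\bf b} implies {\bf c}. Assume {\bf c}, and choose a lattice $T$ which is stable under $\rho$. Since {\bf a} is \'etale local, we may replace $Z$ by the covering which trivializes $T/2pT$. Then the image of $\rho$ is torsion free, so the inertia group of some vertical valuation acts trivially. Let $\Uh$ be a smooth affine $\oZ_p$-scheme attached to this valuation as above.

For each $n$, the covering of the generic fibre of $\Uh$ defined by $T/p^nT$ is unramified at the generic point of the special fibre. This situation descends to the ring of integers of a finite extension of $\Q_p$. By Zariski--Nagata purity the covering extends to a finite \'etale covering of $\Uh$. So $T$ extends to an \'etale $\Z_p$-local system on $\Uh$. By \'etale descent, the sheaves $T\otimes\Oh_{\Uh}/p^n$ define a vector bundle on the $p$-adic completion of $\Uh\otimes\eo$. Its generic fibre $E$ is a bundle on a non-empty affinoid open subset of $Z^{\an}$, and there we have $E\otimes\hOh\cong\Vh$ by construction. Now {\bf a} follows from (\ref{eq:7}).
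\end{proof}

We return to the projective curve $X$ and obtain the $\Q_p$-rational part of the essential image of the functor $E\mapsto\rho_{E,x}$.

\begin{cor}
\label{c:curves}
Let $\rho:\pi_1(X,x)\to\GL_r(\Z_p)$ be continuous. Let $X'\to X$ be the covering defined by the kernel of $\rho$ modulo $2p$, and let $\eX'$ be any semistable model of $X'$. The following are equivalent.\\
{\bf a}\quad $\rho\otimes\C_p\cong\rho_{E,x}$ for a bundle $E$ in $\eB^{ps}$.\\
{\bf b}\quad The inertia group of one vertical valuation has finite image under $\rho$.\\
{\bf c}\quad The restriction of $\rho$ to $\pi_1(X')$ factors through the specialization map $\pi_1(X')\to\pi_1(\eX'_k)$.
\end{cor}

\begin{proof}
By theorem \ref{t:known}, condition {\bf a} implies that $\rho$ comes from a vector bundle over $X^{\an}$. Conversely, suppose that $\rho\otimes\hOh\cong E\otimes\hOh$. Then $E$ is trivial on $\tX$, and $H^0(\tX,E)\cong\rho\otimes\C_p$ by fact ii). By proposition \ref{p:normal} and theorem \ref{t:known}, $E$ lies in $\eB^{ps}$ and has the representation $\rho\otimes\C_p$. So {\bf a} and {\bf b} are equivalent by theorem \ref{t:ram}. It is clear that {\bf c} implies {\bf b}.

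Assume {\bf b}. The group $\rho(\pi_1(X'))$ is pro-$p$ and torsion free. By theorem \ref{t:ram}, every finite quotient of it defines a covering of $X'$ which is unramified at all generic points of $\eX'_k$. We descend to a sufficiently large finite extension of $\Q_p$. There the semistable model is log regular for the log structure given by its special fibre. By the log purity theorem of Fujiwara and Kato, \cite{Il}, Theorem 7.6, the covering extends to a Kummer \'etale covering of the model. The inertia groups of a Kummer \'etale Galois covering have order prime to $p$. Since the Galois group is a $p$-group, the extended covering is \'etale. This gives {\bf c}.
\end{proof}

For instance, suppose that $X$ has a semistable model with $H^1_{\mathrm{\acute{e}t}}(\eX_k,\F_p)=0$. Then no non-trivial representation $\pi_1(X,x)\to1+2pM_r(\Z_p)$ comes from a vector bundle, and each of them is infinitely ramified at every vertical valuation.

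We close with a remark on coefficients. For a representation over a finite extension $F$ of $\Q_p$, we can apply the corollary to the underlying $\Q_p$-representation. It shows that finite ramification at one vertical valuation is equivalent to the condition that the conjugates under all embeddings $F\hookrightarrow\C_p$ come from vector bundles. Our criterion does not describe the representations for which only some of the conjugates do.

\end{document}
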